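\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\wn}[1]{\lVert #1\rVert_{\mathrm w}}
\newcommand{\tn}[1]{\lVert #1\rVert_{\T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
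\DeclareMathOperator{\pv}{p.v.}

\title[Rough operators with kernels in $L(\log L)^\alpha$]
{Failure of weak type $(1,1)$ for rough operators\\
with kernels in $L(\log L)^\alpha$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $\alpha<1/2$ and all large dimensions, we construct an odd angular
kernel in $L(\log L)^\alpha$ whose rough maximal operator and rough singular
integral are not of weak type $(1,1)$. A positive power of the logarithm is
needed in every dimension $d\ge6$, so Stein's question on integrable kernels
has a strongly negative answer there. We also show that an average of $N$
directional Hilbert transforms can have weak type norm at least
$(\log N)^{1-\varepsilon}$ in high dimensions, so the exponent in the
Stein--Weiss bound is optimal. The proof repeats a resonance between lattice
directions and periodic layers at many scales, along a critical branching
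process.
\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge2$, let $\sigma$ be surface measure on $S^{d-1}$, and let
$\Omega\in L_1(S^{d-1})$. We consider the rough maximal operator
\[
M_\Omega f(x)=\sup_{r>0}\frac1{r^d}\int_{|y|<r}|\Omega(y/|y|)f(x-y)|\dd y
\]
and, when $\Omega$ has mean zero, the operators
\[
T_{\Omega,\varepsilon}f(x)=\int_{|y|>\varepsilon}
\frac{\Omega(y/|y|)}{|y|^d}f(x-y)\dd y,\quad
T_\Omega f=\lim_{\varepsilon\to0}T_{\Omega,\varepsilon}f,\quad
T_{\Omega,*}f=\sup_{\varepsilon>0}|T_{\Omega,\varepsilon}f|.
\]
By the method of rotations of Calder\'on and Zygmund \cite{CZ}, $M_\Omega$ is
bounded on $L_p(\R^d)$ for $1<p<\infty$, and so are $T_\Omega$ and
$T_{\Omega,*}$ when $\Omega$ is odd. The method breaks down at $p=1$, because
weak $L_1$ is not normable.

The endpoint theory has been built on the hypothesis $\Omega\in L\log L$.
After the work of Christ \cite{Christ}, Christ and Rubio de Francia \cite{CR}
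proved under this hypothesis that $M_\Omega$ is of weak type $(1,1)$. The
same conclusion for $T_\Omega$ is due to them in the plane (see also
\cite{Hofmann}) and to Seeger \cite{Seeger} in general, and for
$T_{\Omega,*}$ it is due to Lai \cite{Lai}. Operator-valued versions were
recently obtained for $T_\Omega$ in \cite{CLW,HWWX}, and for the maximal
truncations by Cao and Li \cite{CL}.

For even kernels, $L\log L$ is already forced by the $L_2$ theory \cite{WZ}.
There is no such obstruction for $M_\Omega$, or for $T_\Omega$ with $\Omega$
odd. Stein \cite{Stein} asked whether $M_\Omega$ is of weak type $(1,1)$ for
every $\Omega\in L_1(S^{d-1})$; see also \cite{CR} and
\cite[Question~8]{GS}. The answer is positive for kernels of finite entropy
(R.~Fefferman \cite{Fefferman}), for certain monotone kernels in the plane
(Hudson \cite{Hudson}), and on radial functions (Sj\"ogren and Soria
\cite{SS}). The recent paper of Chen and Ji \cite{CJ} gives a further
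sufficient condition and records the question as open. We show that in high
dimensions the weak type inequality fails not only for $L_1$ kernels, but for
kernels within a power of the logarithm of the known sufficient conditions.

We use two scales of conditions. For $\alpha\ge0$, write
$\Omega\in L(\log L)^\alpha$ if
$\int|\Omega|\log^\alpha(e+|\Omega|)\dd\sigma<\infty$. For $\beta\ge0$, write
$\Omega\in\mathcal E_\beta$ if there are spherical caps $B_i$ and numbers
$a_i>0$ with
\[
|\Omega|\le\sum_ia_i\frac{\one_{B_i}}{\sigma(B_i)},\qquad
\sum_ia_i\log^\beta(e+1/a_i)<\infty.
\]
The maximal operators of normalized caps are uniformly of weak type $(1,1)$.
Hence the summation lemma of E.~M.~Stein and N.~J.~Weiss \cite{SW} shows that
$M_\Omega$ is of weak type $(1,1)$ for $\Omega\in\mathcal E_1$; this is the
mechanism behind \cite{Fefferman}. The class introduced in \cite{CJ}
corresponds to $\sum_ia_i^{1/2}<\infty$. Put
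\[
\beta_d=1-\frac4{d-1}.
\]

\begin{theorem}\label{thm:main}
Let $d\ge6$. There is a real odd function $\Omega$ on $S^{d-1}$ such that
\[
\Omega\in L(\log L)^\alpha\quad\text{for all }0\le\alpha<\beta_d/2,
\qquad
\Omega\in\mathcal E_\beta\quad\text{for all }0\le\beta<\beta_d,
\]
and none of $M_\Omega$, $T_\Omega$, $T_{\Omega,*}$ is of weak type $(1,1)$.
\end{theorem}

For an operator $T$, let
\[
\wn T=\sup\frac{\lambda\,|\{|Tf|\ge\lambda\}|}{\|f\|_1},
\]
where $\lambda>0$ and $f\ne0$ is bounded with compact support. For
$\xi\in\R^d\setminus\{0\}$, let $H_\xi f(x)=\pv\int_\R f(x-r\xi)\dd r/r$.
Denote by $W_d(N)$ the supremum of $\wn{\sum_{i=1}^Na_iH_{\xi_i}}$ over all
directions $\xi_i$ and all $a_i\ge0$ with $\sum_ia_i=1$. The Stein--Weiss
lemma gives $W_d(N)\le C\log N$ for $N\ge2$, with an absolute constant $C$.

\begin{theorem}\label{thm:quant}
Let $d\ge6$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
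\item For every large $s$ there is an odd $\Omega$ with $\|\Omega\|_1=1$,
$\|\Omega\|_\infty\le e^s$ and
\[
\min\{\wn{M_\Omega},\wn{T_\Omega}\}\ge c_d\Big(\frac s{\log s}\Big)^{\beta_d/2}.
\]
\item For every large $N$,
\[
W_d(N)\ge c_d\Big(\frac{\log N}{\log\log N}\Big)^{\beta_d}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Since $\beta_d\to1$, the exponent $1$ in the condition $\mathcal E_1$, and in
the bound $W_d(N)\le C\log N$, is the best one that is valid in all
dimensions. In the scale $L(\log L)^\alpha$, no exponent below $1/2$ is valid
in all dimensions. This applies also to the operator-valued theorem of
\cite{CL}, even for odd kernels; see Appendix~\ref{sec:app}. We do not decide
the range $\beta_d/2\le\alpha<1$, and we prove nothing for $d\le5$.
\end{remark}

Each dyadic piece of the kernel is bounded on $L_1$. A counterexample must
therefore make many radial scales produce values of the same height on
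essentially disjoint sets. The difficulty is that the scales interfere. A
function concentrated along long segments is usually even more concentrated
along short ones, and the short scales then produce values that are too high
on a set that is too small.

We hide the concentration from the short scales. Put $D=d-1$. Our function
lives on thin horizontal layers at integer heights and is periodic in the
horizontal variable. The slopes of the directions form a block of $m^D$
lattice points, stretched by the factor $1+1/L$. From a point at a typical
fractional height, the lines in these directions meet the nearby layers at
well separated positions modulo the period, and no concentration is seen. At
distances comparable to $L$, the accumulated stretch can cancel the fractional
height, as on a vernier scale. On a proportion $m^{-2}$ of these layers, all
the lines then meet the support at once. This produces values of size
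$m^{D-2}$ on a set of density $m^{-D}$.

We stack $K\approx m^{D/2}$ such configurations, with decreasing values of
$L$. At the distance where one of them resonates, the later ones average out
and the earlier ones act as a critical branching process. The height
$m^{D-2}$ is thus the same for all of them, and their contributions add up to
a weak type ratio $Km^{-2}$. There are $m^{DK}$ directions, and they have to
be prescribed with precision $m^{-O(K^2)}$. This accounts for the two
exponents $\beta_d$ and $\beta_d/2$.

Moment estimates on random trees are a familiar tool for Kakeya sets and
Favard length \cite{BK,PS,CSS}, and we borrow that point of view. The
averaging of the later configurations is the usual variance computation for
multiplicative cascades \cite{KP}. Buczolich and Mauldin \cite{BM} earlier
used periodic functions at widely separated scales to disprove a weak type
$(1,1)$ inequality, for ergodic averages along the squares.

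Section~\ref{sec:pre} sets up the random directions and the random test
function. In Section~\ref{sec:main} we deduce both theorems from three lemmas.
Two of these, on the admissible heights and on the branching process, are
proved in Section~\ref{sec:moments}. The third, on the resonance, is proved in
Section~\ref{sec:resonance}. Appendix~\ref{sec:app} contains consequences for
differentiation and for operator-valued functions. We write $c_d$ and $C_d$
for positive dimensional constants, not necessarily the same at each
occurrence.

\section{Preliminaries}\label{sec:pre}

From now on $D=d-1\ge5$, and points of $\R^d$ are written
$(x,t)\in\R^D\times\R$. Let $\T=\R/\Z$. For a real number or a vector $y$, let
$\tn y$ be the distance from $y$ to the integer lattice in the maximum norm
$|\cdot|_\infty$.

\subsection{Averages of directional operators}

For a probability measure $\nu$ on $[0,1]^D$, define
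\begin{align*}
\HH_\nu f(x,t)&=\int H_{(u,1)}f(x,t)\dd\nu(u),\\
\MM_\nu f(x,t)&=\sup_{L>0}\int_L^{3L}\!\!\int|f(x-ru,t-r)|\dd\nu(u)\frac{\dd r}r.
\end{align*}

\begin{lemma}\label{lem:kernel}
Suppose that $\nu$ has a bounded density $h$, and set
\[
\Omega_\nu(y,r)=\sgn(r)\,|r|^{-d}h(y/r),\qquad (y,r)\in S^{d-1},\ r\ne0.
\]
Then $\Omega_\nu$ is odd, $\|\Omega_\nu\|_1=2$ and
$\|\Omega_\nu\|_\infty\le C_d\|h\|_\infty$. For bounded compactly supported
$f$, we have $\MM_\nu f\le C_dM_{\Omega_\nu}f$, and
$T_{\Omega_\nu}f=\HH_\nu f$ outside the support of $f$.
\end{lemma}

\begin{proof}
The function $\sgn(r)|r|^{-d}h(y/r)$ is odd and homogeneous of degree $-d$ on
$\R^d$, so it is the kernel of $T_{\Omega_\nu}$. The substitution $y=ru$ gives
\[
\sgn(r)|r|^{-d}h(y/r)\dd y\dd r=\dd\nu(u)\,\frac{\dd r}r.
\]
This proves the last assertion. Integrating the absolute value over
$1<|(y,r)|<2$ gives $\|\Omega_\nu\|_1=2$. The two remaining bounds hold
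because $|r|\le|(y,r)|\le\sqrt d\,|r|$ on the support of the kernel.
\end{proof}

\subsection{Two probabilistic inequalities}

If $S\ge0$ is a random variable, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:second}
(\E S)^2\le\PP(S>0)\,\E S^2.
\end{equation}
We also use L\'evy's inequality \cite[Proposition~2.3]{LT}: for independent
symmetric real random variables $\zeta_1,\dots,\zeta_K$ and $\lambda>0$,
\begin{equation}\label{eq:levy}
\PP\Big(\max_j|\zeta_j|\ge\lambda\Big)
\le2\,\PP\Big(\Big|\sum_j\zeta_j\Big|\ge\lambda\Big).
\end{equation}

\subsection{The parameters}

Let $m$ be an integer, large in terms of $d$. Set
\begin{equation}\label{eq:param}
\begin{gathered}
K=\lfloor m^{D/2}\rfloor,\qquad P=8Km,\qquad Q=256\,m^{D+2},\\
R=Q^{K+1},\qquad \rho=R^{-K-1},\qquad L_j=Q^{K+1-j}\quad(1\le j\le K).
\end{gathered}
\end{equation}
Each $L_j$ divides $R$, and $Q\le L_j\le R/Q$. Since $K^2\le m^D$,
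\begin{equation}\label{eq:margin}
\frac{16P}Q\le\frac1{2mK}.
\end{equation}
Put $\KK=\{0,\dots,m-1\}^D$. The next lemma selects the fractional heights at
which the operators will be evaluated.

\begin{lemma}\label{lem:heights}
There is a Borel set $G\subset[\frac1{4m},1-\frac1{4m}]$ with $|G|\ge3/8$ such
that the following assertions hold for every $\tau\in G$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item For each $y\in\T^D$, at most $5^D$ vectors $k\in\KK$ satisfy
$\tn{y-\tau k}\le\frac1{2m}$.
\item Let $\omega,n,n'$ be independent, with $\omega$ uniform on $\T^D$ and
$n,n'$ uniform on $\{0,\dots,P-1\}^D$. For all $y,y'\in\R^D$,
\[
\PP\Big(\tn{\omega-\tau n-y}\le\tfrac1{2m},\
\tn{\omega-\tau n'-y'}\le\tfrac1{2m}\Big)\le\Big(1+\frac1K\Big)^Dm^{-2D}.
\]
\end{enumerate}
\end{lemma}

\subsection{The directions}

A \emph{word} is a sequence $v=k_1\cdots k_j$ of elements of $\KK$, of length
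$|v|=j\le K$. To each word with $|v|<K$, including the empty word, attach a
random \emph{offset} $n_v$, uniform on $\{0,\dots,P-1\}^D$. The offsets are
independent. Put $u_\emptyset=0$. For $|v|=j-1$ and $k\in\KK$, define
\[
u_{vk}=u_v+R^{-j}\big(n_v+(1+L_j^{-1})k\big),\qquad a_v=R^ju_v+n_v.
\]
Then
\begin{equation}\label{eq:lattice}
R^ju_{vk}=a_v+k+L_j^{-1}k,\qquad a_v\in\Z^D.
\end{equation}
The integrality follows by induction from the first identity, because $L_j$
divides $R$.

Let $\kappa$ be either the unit mass at $0$ or normalized Lebesgue measure on
$[0,\rho]^D$. For a word $v$, let $\nu_v$ be the average of the translates of
$\kappa$ by $u_w$, over all words $w$ of length $K$ that begin with $v$. Put
$\nu=\nu_\emptyset$. Thus
\begin{equation}\label{eq:nu}
\nu=m^{-Dj}\sum_{|v|=j}\nu_v\qquad(0\le j\le K).
\end{equation}
The $i$th step adds a vector in $[0,2PR^{-i}]^D$. Summing over $i>j$ and
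adding $\rho$, we obtain
\begin{equation}\label{eq:support}
\supp\nu_v\subset u_v+[0,4PR^{-j-1}]^D\qquad(|v|=j).
\end{equation}
In particular, $\supp\nu\subset[0,1]^D$.

\subsection{The test function}

Define $\phi$ on $\T^D$ by
\[
\phi(y)=\Big(\frac m{1+1/K}\Big)^D
\quad\text{if }\tn y\le\frac{1+1/K}{2m},
\qquad\phi(y)=0\quad\text{otherwise}.
\]
It has integral one. Let $\theta_{i,b}$, for $1\le i\le K$ and integers
$0\le b<R/L_i$, be uniform on $\T^D$, independent of each other and of the
offsets. We call them the \emph{shifts}. For $y\in\R^D$ and
$z\in\{0,\dots,R-1\}$, set
\[
F(y,z)=\prod_{i=1}^K\phi\big(R^iy-\theta_{i,\lfloor z/L_i\rfloor}\big).
\]
The test function is
\[
f(y,t')=\frac1\rho\,\one_{\{|y|_\infty\le2R\}}
\sum_{z=0}^{R-1}\one_{[z,z+\rho]}(t')F(y,z).
\]
Let $\PP_\theta$ and $\E_\theta$ denote probability and expectation with the
offsets fixed. Then
\begin{equation}\label{eq:mass}
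\E_\theta F(y,z)=1,\qquad \E_\theta\|f\|_1=4^DR^d.
\end{equation}

\section{Proof of the main theorems}\label{sec:main}

Both theorems follow from the next proposition. We prove it here using
Lemma~\ref{lem:heights} and two further lemmas, whose proofs are postponed.

\begin{proposition}\label{prop:key}
Let $m$ be large in terms of $d$. For either choice of $\kappa$, the offsets
can be chosen so that
\[
\min\{\wn{\MM_\nu},\wn{\HH_\nu}\}\ge c_d\,m^{D/2-2}.
\]
\end{proposition}

\subsection{Decomposition at an admissible point}

For $t\in[0,R)$, write
\[
\tau=t-\lfloor t\rfloor,\qquad b_j=\lfloor t/L_j\rfloor\quad(1\le j\le K).
\]
Call $(x,t)\in[-R,R]^D\times[0,R)$ \emph{admissible} if $\tau\in G$ and no
$b_j$ is congruent to $0$ or $1$ modulo $Q$. The residues of the $b_j$ are $K$
of the digits of $\lfloor t\rfloor$ in base $Q$. Hence the set $\mathcal A$ of
admissible points satisfies
\begin{equation}\label{eq:admissible}
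|\mathcal A|=(2R)^DR\,(1-2/Q)^K|G|\ge R^d.
\end{equation}

Fix $(x,t)\in\mathcal A$. Since $\tau>\rho$, this point lies outside the
support of $f$. Also $|x-ru|_\infty\le2R$ for $|r|\le R$ and $u\in\supp\nu$.
Therefore
\[
\HH_\nu f(x,t)=\sum_{z=0}^{R-1}Y_z,\qquad
Y_z=\frac1\rho\int_z^{z+\rho}\!\!\int F\big(x-(t-t')u,z\big)\dd\nu(u)
\frac{\dd t'}{t-t'}.
\]
For $1\le j\le K$, define
\[
J_j=\{z\in\Z:\lfloor z/L_j\rfloor=b_j-2\},\qquad X_j=\sum_{z\in J_j}Y_z.
\]
The set $J_j$ consists of $L_j$ consecutive integers in $[0,R)$. For
$z\in J_j$ and $t'\in[z,z+\rho]$,
\begin{equation}\label{eq:block}
L_j<t-t'<3L_j,\qquad \lfloor z/L_i\rfloor=b_i\quad(i<j).
\end{equation}
The second assertion holds because $b_j$ is not $0$ or $1$ modulo $Q$. It
implies that $J_1,\dots,J_K$ are disjoint. The first assertion and
\eqref{eq:mass} give
\begin{equation}\label{eq:Xj}
0\le X_j\le\MM_\nu f(x,t),\qquad \E X_j\le1.
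\end{equation}

We single out two families of shifts:
\[
\omega_j=R^jx-\theta_{j,b_j},\qquad \vartheta_j=\theta_{j,b_j-2}.
\]
These $2K$ variables are independent and uniform on $\T^D$. The variable
$\vartheta_j$ occurs in $Y_z$ only when $z\in J_j$. Let
$\vartheta_1',\dots,\vartheta_K'$ be further uniform variables, independent of
each other and of everything else. Let $X_j'$ be obtained from $X_j$ by
replacing $\vartheta_j$ with $\vartheta_j'$.

\subsection{Live and resonant words}

The empty word is \emph{live}. If $|v|=j-1$, the word $vk$ is \emph{live} when
$v$ is live and
\begin{equation}\label{eq:live}
\tn{\omega_j-\tau(a_v+k)}\le\frac1{2m}.
\end{equation}
A word $v$ of length $j-1<K$ is \emph{resonant} if
\begin{equation}\label{eq:resonant}
\tn{R^jx-\vartheta_j-\tau a_v}\le\frac1{4m}.
\end{equation}
Liveness does not involve $\vartheta_1,\dots,\vartheta_K$. Given all variables
except $\vartheta_j$, the event \eqref{eq:resonant} has probability
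\[
q=(2m)^{-D}.
\]
Let $Z_j$ be the number of live words of length $j$. Let $S_j$ be the number
of words of length $j-1$ that are both live and resonant, and put
$S=\sum_{j=1}^KS_j$.

\begin{lemma}\label{lem:moments}
For $0\le j\le K$, we have $\E Z_j=1$ and $\E Z_j^2\le C_dK$. Moreover,
\[
\E S=Kq,\qquad \E S^2\le C_dKq.
\]
\end{lemma}

The height at which all the scales contribute is
\[
\lambda=\frac{e^{-D}}{48}\,m^{D-2}.
\]

\begin{lemma}\label{lem:resonance}
Let $1\le j\le K$ and $|v|=j-1$. Then
\[
\PP(X_j\ge2\lambda\mid v\text{ is live and resonant})\ge\frac34.
\]
\end{lemma}

\subsection{Adding the scales}

Consider the event
\[
E(x,t)=\{X_j\ge2\lambda\text{ and }X_j'\le\lambda\text{ for some }j\}
\]
and the random variable
\[
S^*=\sum_{j=1}^KS_j\one_{\{X_j\ge2\lambda,\ X_j'\le\lambda\}}\le S.
\]
Lemmas~\ref{lem:moments} and~\ref{lem:resonance} give
\[
\E S^*\ge\frac34Kq-\sum_{j=1}^K\E\big[S_j\one_{\{X_j'>\lambda\}}\big].
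\]
Since $X_j'$ does not depend on $\vartheta_j$, we may integrate in
$\vartheta_j$ first. By the Cauchy--Schwarz inequality,
Lemma~\ref{lem:moments} and \eqref{eq:Xj},
\[
\E\big[S_j\one_{\{X_j'>\lambda\}}\big]
=q\,\E\big[Z_{j-1}\one_{\{X_j'>\lambda\}}\big]
\le C_d\,q\,(K/\lambda)^{1/2}.
\]
Now $K/\lambda\le C_dm^{2-D/2}$, which tends to zero because $D\ge5$. Thus
$\E S^*\ge Kq/2$ for large $m$. By \eqref{eq:second},
\begin{equation}\label{eq:event}
\PP(E(x,t))\ge\PP(S^*>0)\ge\frac{(Kq/2)^2}{\E S^2}\ge c_dKq.
\end{equation}

\subsection{Completion of Proposition~\ref{prop:key}}

Integrate \eqref{eq:event} over $\mathcal A$. By \eqref{eq:admissible} and
Fubini's theorem, we can fix the offsets so that
\begin{equation}\label{eq:fixed}
\int_{\mathcal A}\PP_\theta(E(x,t))\dd x\dd t\ge c_dKqR^d.
\end{equation}
This fixes $\nu$. By \eqref{eq:Xj},
\[
\PP_\theta(E(x,t))\le\PP_\theta\big(\MM_\nu f(x,t)\ge2\lambda\big).
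\]

For the singular integral, condition on all shifts other than
$\vartheta_1,\dots,\vartheta_K$. As the sets $J_j$ are disjoint, $X_j-X_j'$ is
then a function of $(\vartheta_j,\vartheta_j')$ alone. These differences are
therefore conditionally independent and symmetric. Moreover,
\[
\sum_j(X_j-X_j')=\HH_\nu f(x,t)-\HH_\nu f'(x,t),
\]
where $f'$ is obtained from $f$ by replacing every $\vartheta_j$ with
$\vartheta_j'$. The functions $f$ and $f'$ have the same law. Hence
\eqref{eq:levy} gives
\begin{align*}
\PP_\theta(E(x,t))
&\le\PP_\theta\Big(\max_j|X_j-X_j'|\ge\lambda\Big)\\
&\le2\,\PP_\theta\Big(\Big|\sum_j(X_j-X_j')\Big|\ge\lambda\Big)
\le4\,\PP_\theta\big(|\HH_\nu f(x,t)|\ge\lambda/2\big).
\end{align*}

Let $T$ be either $\MM_\nu$ or $\HH_\nu$. From \eqref{eq:fixed} and
\eqref{eq:mass},
\[
c_dKqR^d\le\E_\theta\big|\{|Tf|\ge\lambda/2\}\cap\mathcal A\big|
\le\frac2\lambda\wn T\,\E_\theta\|f\|_1
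=\frac{2\cdot4^D}\lambda\wn T\,R^d.
\]
Thus $\wn T\ge c_d\lambda Kq\ge c_dm^{D/2-2}$, which proves the proposition.

Only points outside the support of $f$ were used. So, when $\kappa$ is the
normalized Lebesgue measure, Lemma~\ref{lem:kernel} transfers both bounds to
the kernel $\Omega^{(m)}=\Omega_\nu/2$. Since $D/2-2=D\beta_d/2$, we obtain
\begin{equation}\label{eq:Omega-m}
\|\Omega^{(m)}\|_1=1,\qquad
\min\{\wn{M_{\Omega^{(m)}}},\wn{T_{\Omega^{(m)}}}\}\ge c_dm^{D\beta_d/2}.
\end{equation}

\subsection{Completion of Theorem~\ref{thm:quant}}

The density of $\nu$ is at most $\rho^{-D}=Q^{D(K+1)^2}$. Hence
\begin{equation}\label{eq:size}
\log\|\Omega^{(m)}\|_\infty\le C_dm^D\log m.
\end{equation}
Given a large $s$, choose the largest $m$ for which the right-hand side is at
most $s$. Then $m^D\ge c_ds/\log s$, and (i) follows from \eqref{eq:Omega-m}.

For (ii), let $\kappa$ be the unit mass. Then $\HH_\nu$ is an average of
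$N_m=m^{DK}$ directional Hilbert transforms, and
\begin{equation}\label{eq:number}
\log N_m\le Dm^{D/2}\log m.
\end{equation}
Choose the largest $m$ for which the right-hand side is at most $\log N$. Then
$m^{D/2}\ge c_d\log N/\log\log N$. Since $W_d$ is nondecreasing,
Proposition~\ref{prop:key} gives $W_d(N)\ge c_d(m^{D/2})^{\beta_d}$, as
required.

\subsection{Completion of Theorem~\ref{thm:main}}

For $\ell\ge\ell_0(d)$, put
\[
\Omega_\ell=\Omega^{(2^\ell)},\qquad \gamma_\ell=\ell\,2^{-\ell D\beta_d/2}.
\]
For a sequence $\epsilon=(\epsilon_\ell)$ with values in $\{1,2\}$, define the
odd function
\[
\Omega=\sum_{\ell\ge\ell_0}\epsilon_\ell\gamma_\ell\Omega_\ell.
\]
All the terms have the sign of the last coordinate, so
$|\Omega|=\sum_\ell\epsilon_\ell\gamma_\ell|\Omega_\ell|$.

\subsubsection{The size of the kernel}
Let $\gamma=\sum_\ell\epsilon_\ell\gamma_\ell$. The function
$a\mapsto a\log^\alpha(e+a)$ is convex on $[0,\infty)$. Jensen's inequality
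with weights $\epsilon_\ell\gamma_\ell/\gamma$, together with \eqref{eq:size},
gives
\begin{align*}
\int|\Omega|\log^\alpha(e+|\Omega|)\dd\sigma
&\le\sum_\ell\epsilon_\ell\gamma_\ell
\int|\Omega_\ell|\log^\alpha(e+\gamma|\Omega_\ell|)\dd\sigma\\
&\le C_d\sum_\ell\gamma_\ell\,(\ell\,2^{\ell D})^\alpha.
\end{align*}
The series converges for $\alpha<\beta_d/2$.

The points $(y,r)\in S^{d-1}$ for which $y/r$ lies in a given cube of side
$\rho$ are contained in two caps of measure at most $C_d\rho^D$. Consequently,
$|\Omega^{(m)}|$ is bounded by $C_d/N_m$ times a sum of $2N_m$ normalized
caps. By \eqref{eq:number}, the resulting majorant of $|\Omega|$ satisfies
\[
\sum_ia_i\log^\beta(e+1/a_i)
\le C_d\sum_\ell\gamma_\ell\,(\ell\,2^{\ell D/2})^\beta.
\]
This is finite for $\beta<\beta_d$.

\subsubsection{The maximal operator}
We have $M_\Omega f\ge\gamma_\ell M_{\Omega_\ell}f$ for each $\ell$. By
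\eqref{eq:Omega-m}, $\wn{M_\Omega}\ge c_d\ell$ for all $\ell\ge\ell_0$,
whatever $\epsilon$ is.

\subsubsection{The singular integral}
By \eqref{eq:Omega-m}, there are a constant $c>0$, numbers $\lambda_\ell>0$
and nonzero bounded compactly supported functions $f_\ell$ such that
\[
\lambda_\ell\big|\{|\gamma_\ell T_{\Omega_\ell}f_\ell|\ge\lambda_\ell\}\big|
\ge c\,\ell\,\|f_\ell\|_1.
\]
Let $A_\ell$ be the set of sequences $\epsilon$ for which
\[
\lambda_\ell\big|\{|T_\Omega f_\ell|\ge\lambda_\ell/2\}\big|
\ge\tfrac12c\,\ell\,\|f_\ell\|_1.
\]
This is a Borel set, since the method of rotations makes
$\epsilon\mapsto T_\Omega f_\ell$ continuous into $L_2$. If two sequences
differ only in the $\ell$th entry, their kernels differ by
$\pm\gamma_\ell\Omega_\ell$. At least one of the two therefore belongs to
$A_\ell$. Thus each $A_\ell$ has measure at least $1/2$ for the uniform
product measure, and some $\epsilon$ belongs to infinitely many $A_\ell$. For
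this sequence, $\wn{T_\Omega}=\infty$. Since
$T_{\Omega,*}f\ge|T_\Omega f|$ almost everywhere for $f\in L_2$, also
$\wn{T_{\Omega,*}}=\infty$. Theorem~\ref{thm:main} is proved.

\section{Proofs of Lemmas~\ref{lem:heights} and~\ref{lem:moments}}
\label{sec:moments}

\begin{proof}[Proof of Lemma~\ref{lem:heights}]
Let $\chi$ be the indicator of the arc $\{\tn y\le1/(2m)\}$ in $\T$, and put
\[
\Psi(\tau)=m^2\sum_{p\in\Z}|\widehat\chi(p)|^2
\Big|\frac1P\sum_{n=0}^{P-1}e^{2\pi ipn\tau}\Big|^2.
\]
Let $G$ consist of those $\tau\in[0,1)$ for which
\[
\tn{p\tau}\ge\frac1{4m}\quad(1\le p<m),\qquad \Psi(\tau)\le1+\frac1K.
\]
The first condition fails on a set of measure at most $(m-1)/(2m)<1/2$. The
term $p=0$ of $\Psi$ equals $1$, and the other terms are nonnegative. By
Parseval's identity,
\[
\int_0^1(\Psi(\tau)-1)\dd\tau
=\frac{m^2}P\sum_{p\ne0}|\widehat\chi(p)|^2\le\frac mP=\frac1{8K}.
\]
So the second condition fails on a set of measure at most $1/8$, and
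$|G|\ge3/8$. The case $p=1$ of the first condition shows that
$G\subset[\frac1{4m},1-\frac1{4m}]$.

Let $\tau\in G$. The points $0,\tau,\dots,(m-1)\tau$ are $1/(4m)$-separated in
$\T$. A closed arc of length $1/m$ contains at most five of them. Applying
this in each coordinate proves (i).

In (ii) the coordinates are independent. In a single coordinate, integration
in $\omega$ gives
\begin{align*}
\E\big[\chi(\omega-\tau n-y)\chi(\omega-\tau n'-y')\big]
&=\sum_{p\in\Z}|\widehat\chi(p)|^2\,\E\,e^{2\pi ip(\tau n'+y'-\tau n-y)}\\
&\le m^{-2}\Psi(\tau).
\end{align*}
The product of these $D$ bounds proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Let $\mathcal F_j$ be the $\sigma$-algebra generated by
$\omega_1,\dots,\omega_j$ and the offsets $n_v$ with $|v|<j$. It determines
the points $u_v$ with $|v|\le j$, and which of these words are live. For
$|v|=j-1$, put
\[
U_v=\#\Big\{k\in\KK:\tn{\omega_j-\tau n_v-\tau(R^ju_v+k)}\le\frac1{2m}\Big\}.
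\]
By \eqref{eq:live}, $Z_j$ is the sum of $U_v$ over the live words of length
$j-1$. The variable $\omega_j$ and the offsets of these words are independent
of each other and of $\mathcal F_{j-1}$. Since $\#\KK=m^D$,
Lemma~\ref{lem:heights} gives
\[
\E[U_v\mid\mathcal F_{j-1}]=1,\qquad U_v\le5^D,\qquad
\E[U_vU_{v'}\mid\mathcal F_{j-1}]\le(1+1/K)^D\quad(v\ne v').
\]
Hence $\E Z_j=\E Z_{j-1}=1$ and
\[
\E Z_j^2\le(1+1/K)^D\,\E Z_{j-1}^2+5^D.
\]
Starting from $Z_0=1$, we get $\E Z_j^2\le e^D(1+5^Dj)\le C_dK$.

Integration in $\vartheta_j$ gives $\E S_j=q\,\E Z_{j-1}=q$. For $i\ne j$,
integration in $\vartheta_i$ and $\vartheta_j$ gives
\[
\E S_iS_j=q^2\,\E Z_{i-1}Z_{j-1}\le C_dKq^2.
\]
To estimate $\E S_j^2$, condition on $\mathcal F_{j-1}$ and apply
Lemma~\ref{lem:heights}(ii) with $\omega=R^jx-\vartheta_j$. Two distinct words
of length $j-1$ are both resonant with conditional probability at most
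$(1+1/K)^Dm^{-2D}\le C_dq^2$. Thus
\[
\E S_j^2\le q+C_dq^2\,\E Z_{j-1}^2\le q+C_dKq^2.
\]
Summing over $i$ and $j$, and using $K^2q\le1$, we conclude that
\[
\E S^2\le Kq+C_dK^3q^2\le C_dKq.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:resonance}}\label{sec:resonance}

Condition on the offsets and on the shifts $\theta_{i,b}$ with $i\le j$. These
variables determine whether $v$ is live and resonant, and we assume that it
is. In this section, probabilities and expectations refer to the remaining
shifts.

\subsection{The first \texorpdfstring{$j$}{j} factors}

Define
\[
V=\Big\{z\in J_j:\Big\|\tau+\frac{t-z}{L_j}\Big\|_{\T}\le\frac1{4m^2}\Big\}.
\]
As $z$ runs over $J_j$, the numbers $\tau+(t-z)/L_j$ run over $L_j$ equally
spaced points of $\T$. Since $L_j\ge4m^2$,
\begin{equation}\label{eq:window}
\#V\ge\frac{L_j}{2m^2}-1\ge\frac{L_j}{4m^2}.
\end{equation}

Let $z\in V$, $0\le\eta\le\rho$ and $u\in\supp\nu_v$, and put
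$y=x-(t-z-\eta)u$. Choose a word $w=k_1\cdots k_K$ beginning with $v$ such
that $u\in\supp\nu_w$. Write $w_i=k_1\cdots k_i$, so that $w_{j-1}=v$. For
$i\le j$, \eqref{eq:lattice} and \eqref{eq:support} give
\[
\big|R^iu-(a_{w_{i-1}}+k_i+L_i^{-1}k_i)\big|_\infty\le\frac{4P}R.
\]
We have $0<t-z<3L_j\le3R/Q$ and $|\eta R^iu|_\infty\le1/R$. Also
$t-z\equiv\tau\pmod1$, and $a_{w_{i-1}}+k_i$ is an integer vector. It follows
that
\begin{equation}\label{eq:phase}
\Big\|R^iy-\Big(R^ix-\tau(a_{w_{i-1}}+k_i)-\frac{t-z}{L_i}k_i\Big)\Big\|_{\T}
\le\frac{13P}Q.
\end{equation}

Suppose first that $i<j$. By \eqref{eq:block}, the $i$th factor of $F(y,z)$
uses the shift $\theta_{i,b_i}$. The word $w_i$ is live, and
$|(t-z)k_i/L_i|_\infty\le3m/Q\le3P/Q$. Hence \eqref{eq:live},
\eqref{eq:phase} and \eqref{eq:margin} give
\[
\tn{R^iy-\theta_{i,b_i}}\le\frac1{2m}+\frac{16P}Q\le\frac{1+1/K}{2m}.
\]
The $j$th factor uses the shift $\vartheta_j$. By the definition of $V$,
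\[
\Big\|\Big(\tau+\frac{t-z}{L_j}\Big)k_j\Big\|_{\T}\le\frac1{4m}
\qquad\text{for every }k_j\in\KK.
\]
This is the resonance. Together with \eqref{eq:resonant} and \eqref{eq:phase},
it gives
\[
\tn{R^jy-\vartheta_j}\le\frac1{4m}+\frac1{4m}+\frac{13P}Q
\le\frac{1+1/K}{2m}.
\]
Thus each of the first $j$ factors of $F(y,z)$ equals $m^D(1+1/K)^{-D}$, and
\begin{equation}\label{eq:lower}
F(y,z)\ge e^{-D}m^{Dj}\,\Pi_z(\eta,u),\qquad
\Pi_z(\eta,u)=\prod_{i=j+1}^K\phi\big(R^iy-\theta_{i,\lfloor z/L_i\rfloor}\big).
\end{equation}

Put
\[
\Gamma(\eta,u)=\frac1{\#V}\sum_{z\in V}\Pi_z(\eta,u),\qquad
\Gamma=\frac1\rho\int_0^\rho\!\!\int\Gamma(\eta,u)\dd\nu_v(u)\dd\eta.
\]
All terms of $X_j$ are nonnegative, and $\nu\ge m^{-D(j-1)}\nu_v$ by
\eqref{eq:nu}. Therefore \eqref{eq:block}, \eqref{eq:window} and
\eqref{eq:lower} yield
\begin{equation}\label{eq:XGamma}
X_j\ge\frac{\#V}{3L_j}\,m^{-D(j-1)}e^{-D}m^{Dj}\,\Gamma
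\ge\frac{e^{-D}}{12}m^{D-2}\,\Gamma=4\lambda\Gamma.
\end{equation}

\subsection{The remaining factors}

If $j=K$, then $\Gamma=1$ and the lemma follows. Assume $j<K$, and fix $\eta$
and $u$. Each $\Pi_z=\Pi_z(\eta,u)$ has mean one. For $z,z'\in V$, let
$i(z,z')$ be the largest $i\in\{j,\dots,K\}$ with
$\lfloor z/L_i\rfloor=\lfloor z'/L_i\rfloor$.

If $i(z,z')=j$, then $\Pi_z$ and $\Pi_{z'}$ are independent. If
$i(z,z')=i>j$, they share exactly $i-j$ shifts. Since $\phi\le m^D$ and
$\int\phi=1$, we then have
\[
\E\,\Pi_z\Pi_{z'}\le m^{D(i-j)}.
\]
For fixed $z$, at most $L_i=L_jQ^{j-i}$ integers $z'$ have $i(z,z')=i$. By
\eqref{eq:window} and \eqref{eq:param},
\[
\E\big(\Gamma(\eta,u)-1\big)^2
\le\frac{L_j}{\#V}\sum_{i=j+1}^K\Big(\frac{m^D}Q\Big)^{i-j}
\le4m^2\cdot\frac{2m^D}Q=\frac1{32}.
\]
Jensen's inequality gives $\E(\Gamma-1)^2\le1/32$, and so
$\PP(\Gamma<1/2)\le1/8$. By \eqref{eq:XGamma}, $X_j\ge2\lambda$ with
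conditional probability at least $7/8$. This proves
Lemma~\ref{lem:resonance}.\qed

\appendix
\section{Differentiation and operator-valued functions}\label{sec:app}

Let $d\ge6$ and let $\Omega$ be the kernel of Theorem~\ref{thm:main}.

\subsection{Divergence almost everywhere}

We use the random translation argument of Stein \cite{SteinLimits} and Sawyer
\cite{Sawyer}.

\begin{corollary}
There is a nonnegative $f\in L_1(\R^d)$ such that
\[
\limsup_{r\to0}\frac1{r^d}\int_{|y|<r}|\Omega(y/|y|)|f(x-y)\dd y=\infty
\qquad\text{for almost every }x\in\R^d.
\]
\end{corollary}

\begin{proof}
Since $\wn{M_\Omega}=\infty$, for each $\ell\ge1$ there are $g_\ell\ge0$, a
radius $r_\ell$ and a bounded set $E_\ell$ with the following properties. We
have $|E_\ell|>4^\ell\|g_\ell\|_1$, and at each point of $E_\ell$ one of the
above averages of $g_\ell$, of radius at most $r_\ell$, exceeds $\ell$. After
a dilation we may assume that $r_\ell\le1/\ell$ and
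$E_\ell\subset[-\frac12,\frac12]^d$.

Let $f_\ell$ be the sum of $\lceil2^\ell/|E_\ell|\rceil$ translates of
$g_\ell$ by independent vectors, uniform in $[-\ell-1,\ell+1]^d$. Then
$\|f_\ell\|_1\le2^{1-\ell}$. A point of $[-\ell,\ell]^d$ lies in none of the
corresponding translates of $E_\ell$ with probability at most
$\exp(-2^\ell(2\ell+2)^{-d})$. By the Borel--Cantelli lemma and Fubini's
theorem, $f=\sum_\ell f_\ell$ almost surely has the required property.
\end{proof}

\subsection{The operator-valued inequality}

Let $\mathcal N\ne\{0\}$ be a von Neumann algebra with a normal semifinite
faithful trace $\operatorname{tr}$. Let $\varphi$ be the product trace on
$\mathcal B=L_\infty(\R^d)\,\overline\otimes\,\mathcal N$.

\begin{corollary}
There is no constant $C$ such that, for all $g\in L_1(\mathcal B)$ and
$\lambda>0$, some projection $p\in\mathcal B$ satisfies
\[
\sup_{\varepsilon>0}\|p\,(T_{\Omega,\varepsilon}g)\,p\|_\infty\le\lambda,
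\qquad\lambda\varphi(1-p)\le C\|g\|_1.
\]
\end{corollary}

\begin{proof}
Suppose that $C$ exists. Take $g=f\otimes p_0$, where $f$ is a bounded
compactly supported scalar function and $p_0\in\mathcal N$ is a nonzero
projection of finite trace. The truncations converge in $L_2$ to
$a=T_\Omega f\otimes p_0$, so $\|pap\|_\infty\le\lambda$. Write
\[
a=pap+(1-p)a+pa(1-p).
\]
Each of the last two terms has support of trace at most $\varphi(1-p)$. The
subadditivity of distribution functions \cite{FK} gives
\[
\operatorname{tr}(p_0)\,|\{|T_\Omega f|>\lambda\}|\le2\varphi(1-p)
\le\frac{2C}\lambda\operatorname{tr}(p_0)\|f\|_1.
\]
This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} M. Bateman and N. H. Katz, \emph{Kakeya sets in Cantor
directions}, Math. Res. Lett. \textbf{15} (2008), 73--81.

\bibitem{BM} Z. Buczolich and R. D. Mauldin, \emph{Divergent square averages},
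Ann. of Math. (2) \textbf{171} (2010), 1479--1530.

\bibitem{CZ} A. P. Calder\'on and A. Zygmund, \emph{On singular integrals},
Amer. J. Math. \textbf{78} (1956), 289--309.

\bibitem{CL} J. Cao and W. Li, \emph{Weak type $(1,1)$ estimates for
noncommutative maximal truncated rough singular integrals}, arXiv:2610.33284.

\bibitem{CLW} J. Cao, W. Li and L. Wu, \emph{Weak type $(1,1)$ estimates for
noncommutative rough singular integrals}, arXiv:2610.15633.

\bibitem{CSS} A. Chang, P. Shmerkin and V. Suomala, \emph{Sharp Favard length
of random Cantor sets}, arXiv:2512.17753.

\bibitem{CJ} Y. Chen and Z. Ji, \emph{Hausdorff--Choquet angular spaces and
weak-type $(1,1)$ bounds for rough maximal operators}, arXiv:2609.03785.

\bibitem{Christ} M. Christ, \emph{Weak type $(1,1)$ bounds for rough
operators}, Ann. of Math. (2) \textbf{128} (1988), 19--42.

\bibitem{CR} M. Christ and J. L. Rubio de Francia, \emph{Weak type $(1,1)$
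bounds for rough operators. II}, Invent. Math. \textbf{93} (1988), 225--237.

\bibitem{FK} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of
$\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986), 269--300.

\bibitem{Fefferman} R. Fefferman, \emph{A theory of entropy in Fourier
analysis}, Adv. Math. \textbf{30} (1978), 171--201.

\bibitem{GS} L. Grafakos and A. Stefanov, \emph{Convolution
Calder\'on--Zygmund singular integral operators with rough kernels}, in
Analysis of Divergence, Birkh\"auser, Boston, 1999, 119--143.

\bibitem{Hofmann} S. Hofmann, \emph{Weak $(1,1)$ boundedness of singular
integrals with nonsmooth kernel}, Proc. Amer. Math. Soc. \textbf{103} (1988),
260--264.

\bibitem{HWWX} G. Hong, L. Wang, X. Wang and B. Xu, \emph{A noncommutative
weak $L_1$-estimate for rough singular integrals}, arXiv:2610.25339.

\bibitem{Hudson} S. Hudson, \emph{A covering lemma for maximal operators with
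unbounded kernels}, Michigan Math. J. \textbf{34} (1987), 147--151.

\bibitem{KP} J.-P. Kahane and J. Peyri\`ere, \emph{Sur certaines martingales
de Benoit Mandelbrot}, Adv. Math. \textbf{22} (1976), 131--145.

\bibitem{Lai} X. Lai, preprint (2025) on the weak type $(1,1)$ estimate for
maximal truncated rough singular integrals; see also X. Lai and L. Xu,
\emph{Weak type $(1,1)$ bound criterion for maximal truncated singular
integral operators with rough kernels}, arXiv:2610.15820.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces},
Springer, Berlin, 1991.

\bibitem{PS} Y. Peres and B. Solomyak, \emph{How likely is Buffon's needle to
fall near a planar Cantor set?}, Pacific J. Math. \textbf{204} (2002),
473--496.

\bibitem{Sawyer} S. Sawyer, \emph{Maximal inequalities of weak type}, Ann. of
Math. (2) \textbf{84} (1966), 157--174.

\bibitem{Seeger} A. Seeger, \emph{Singular integral operators with rough
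convolution kernels}, J. Amer. Math. Soc. \textbf{9} (1996), 95--105.

\bibitem{SS} P. Sj\"ogren and F. Soria, \emph{Rough maximal functions and
rough singular integral operators applied to integrable radial functions},
Rev. Mat. Iberoam. \textbf{13} (1997), 1--18.

\bibitem{SteinLimits} E. M. Stein, \emph{On limits of sequences of operators},
Ann. of Math. (2) \textbf{74} (1961), 140--170.

\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods,
Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{SW} E. M. Stein and N. J. Weiss, \emph{On the convergence of Poisson
integrals}, Trans. Amer. Math. Soc. \textbf{140} (1969), 35--54.

\bibitem{WZ} M. Weiss and A. Zygmund, \emph{An example in the theory of
singular integrals}, Studia Math. \textbf{26} (1965), 101--111.

\end{thebibliography}
\end{document}
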